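\documentclass[a4paper,11pt]{amsart}

\usepackage[margin=1in,includehead,includefoot]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{rw}{Rok--Walczak Theorem}

\newlist{props}{enumerate}{1}
\setlist[props]{label=\textup{(\roman*)}, noitemsep, topsep=1.5mm, leftmargin=*, widest=viii}

\def\calC{\mathcal{C}}
\def\calF{\mathcal{F}}
\def\calK{\mathcal{K}}
\def\calO{\mathcal{O}}
\def\calS{\mathcal{S}}
\def\setR{\mathbb{R}}

\let\leq\leqslant
\let\geq\geqslant
\let\setminus\smallsetminus

\title{The tight bound on independent sets in~triangle-free~segment~intersection~graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that every triangle-free intersection graph of $n$ line segments in the plane has chromatic number $O(\log\log n)$ and hence an independent set of size $\Omega(n/\log\log n)$.
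Both bounds are best possible.
The proof applies to pseudo-segments and gives a bound polynomial in $\log\log n$ for every fixed clique number.
\end{abstract}

\maketitle

\section{Introduction}

Walczak \cite{Wal15} constructed triangle-free intersection graphs of $n$ segments in the plane whose independent sets have size $O(n/\log\log n)$, refuting a conjecture of Fox and Pach \cite{FoP12}.
They are blow-ups of Burling's graphs \cite{Bur65}, which have chromatic number $\Theta(\log\log n)$ and were represented by segments by Pawlik et al.\ \cite{PKK+14}.
On the other side, the best known bounds have been $O(\log n)$ for the chromatic number and $\Omega(n/\log n)$ for the independence number.
These follow from work of McGuinness \cite{McG00} and, for any fixed clique number, of Suk \cite{Suk14}.
The true order of the chromatic number is the subject of \cite[Problem~1]{PKK+14}; see \cite{Tom26} for a recent account of the gap.
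Upper bounds in terms of $\log\log n$ have been obtained for special classes: rectangle and subtree overlap graphs \cite{KPW15,KW17} and triangle-free intersection graphs of L-shapes \cite{Wal20}.

This paper closes the gap.
A family of \emph{pseudo-segments} is a family of simple arcs any two of which are disjoint or have exactly one common point, where they cross.

\begin{theorem}
Every triangle-free intersection graph of $n$ segments or pseudo-segments in the plane has chromatic number $O(\log\log n)$.
More generally, for fixed $\omega\geq 2$, every intersection graph of $n$ segments or pseudo-segments with clique number at most $\omega$ has chromatic number $O\bigl((\log\log n)^{2^{\omega-1}-1}\bigr)$.
\end{theorem}

The graphs in \cite{Wal15} have $\frac{k+1}{2}\cdot 2^{2^{k-1}-1}$ vertices and independence ratio at most $\frac{2}{k+1}$.
Disjoint copies of the largest one with at most $n$ vertices, with surplus vertices deleted, give examples for every $n$.
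Thus the main result of \cite{Wal15} becomes a tight bound.

\begin{corollary}
Among the triangle-free intersection graphs of $n$ segments in the plane, the minimum independence number is $\Theta(n/\log\log n)$ and the maximum chromatic number is $\Theta(\log\log n)$.
\end{corollary}

The proof builds a hierarchy of depth $O(\log n)$ and spends colors logarithmically in its depth, a plan that originates in \cite{KPW15}.
It also borrows distance layers from Gy\'arf\'as \cite{Gya85}, fundamental cycles from Lipton and Tarjan \cite{LT79}, and a contraction argument from \cite{RW19}, which goes back to \cite{McG00,Suk14}.
The main new step is a bound on the number of disjoint places where curves from distant levels of the hierarchy meet.
The hierarchy is steered so as to destroy these places quickly.

\section{Setup}

Fix $\omega\geq 2$.
A quantity is \emph{bounded} if it is at most a function of $\omega$, and all implicit constants depend only on $\omega$.
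Graph terms applied to a family of curves refer to its intersection graph.
Apart from classical facts on planar graphs, we need only the following result \cite[Theorem~1]{RW19}.

\begin{rw}
For every $t\geq 1$ there is a function $f_t$ with the following property.
If a family of curves has clique number at most $\omega$, and each of its members meets a fixed curve in at least one and at most $t$ points, then its chromatic number is at most $f_t(\omega)$.
\end{rw}

We use it with $t\leq 4$.
The fixed curve may be closed, as it can be opened at a point lying on no member of the family.

It suffices to consider pseudo-segments.
Indeed, the segments on a common line form an interval graph, so $\omega$ colors make collinear segments disjoint.
A slight extension then turns each color class into a family of pseudo-segments with the same intersection graph.
Let $\chi_\omega(n)$ be the maximum chromatic number of at most $n$ pseudo-segments with clique number at most $\omega$, and let $M=\chi_{\omega-1}(n)^2$.
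We will prove that
\begin{equation}\label{eq:main}
\chi_\omega(n)=O(M\log\log n).
\end{equation}
Since $\chi_1(n)=1$, the theorem follows by induction on $\omega$.

Fix a family of at most $n$ pseudo-segments with clique number at most $\omega$.
We can assume that it is connected, that its curves are polygonal, and that no three of them share a point.
By the Rok--Walczak theorem,
\begin{props}[series=main]
\item\label{p:nbr} the curves that meet any one curve of the family have bounded chromatic number.
\end{props}
Let $\calS_i$ consist of the curves at distance $i$ from some fixed curve.
Layers of the same parity can share their colors, so it is enough to color one layer $\calF=\calS_i$.
By \ref{p:nbr}, we can assume $i\geq 2$.
Discard all later layers.

The union of the remaining curves is a connected plane graph whose vertices are the endpoints, bends and crossing points.
Add edges to obtain a triangulation $H$ of the sphere with the same vertices.
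Let $\Gamma_0$ be the subgraph of $H$ formed by $\calS_0,\ldots,\calS_{i-2}$.
It is connected and disjoint from the curves of $\calF$.

Let $\Gamma$ be any connected subgraph of $H$ containing $\Gamma_0$.
A \emph{piece} of $\Gamma$ is a component of $X\setminus\Gamma$, where $X$ is a curve that meets $\Gamma$.
A \emph{chord} of $\Gamma$ is a piece that contains no endpoint of its curve.
Let $\calC(\Gamma)$ consist of the curves of $\calF$ that avoid $\Gamma$ and cross a chord of $\Gamma$.
The other curves of $\calF$ that avoid $\Gamma$ are \emph{free} for $\Gamma$.
We have the following:
\begin{props}[resume*=main]
\item\label{p:free} a curve free for $\Gamma$ avoids every subarc of a curve with both ends in $\Gamma$; in particular, it is free for every connected subgraph between $\Gamma_0$ and $\Gamma$,
\item\label{p:pieces} the pieces of $\Gamma$ have bounded chromatic number,
\item\label{p:chords} $\calC(\Gamma)$ has chromatic number $O(M)$.
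\end{props}
Property \ref{p:free} holds because such a subarc is covered by $\Gamma$ and its chords.
For \ref{p:pieces}, note that every face $F$ of $\Gamma$ is an open disk.
Choose a closed disk $\Delta_F\subset F$ whose boundary follows $\partial F$ very closely.
This boundary crosses every piece in $F$ once or twice, so the Rok--Walczak theorem applies.
Property \ref{p:chords} is proved in Sections \ref{sec:chords} and~\ref{sec:cliques}, independently of everything in between.

\section{Construction}

We first build a spanning tree $T$ of $H$, starting from a spanning tree of $\Gamma_0$.
Color the pieces of $\Gamma_0$, which cover $\calS_{i-1}$, according to \ref{p:pieces}, and add the color classes to $\Gamma_0$ one at a time.
Each class adds pairwise disjoint arcs, each with an end in the graph built so far.
Attach the new vertices of each arc to that end, along the arc.
Then do the same with the pieces of the resulting graph, which cover $\calF$.
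In the tree $T$ thus obtained, the path $P_v$ from any vertex $v$ to $\Gamma_0$ consists of a bounded number of subarcs of curves.

Let $T^*$ be the dual spanning tree: its nodes are the triangles of $H$, and its edges are dual to the edges outside $T$.
For a set $E$ of edges outside $T\cup\Gamma_0$, let $\Gamma(E)$ be the union of $\Gamma_0$, $E$, and the paths $P_v$ for all ends $v$ of edges in $E$.
Then $T\cap\Gamma(E)$ is a spanning tree of $\Gamma(E)$.
By planar duality, the faces of $\Gamma(E)$ correspond to the subtrees that remain of $T^*$ after deleting the duals of the edges of $\Gamma(E)$.

The \emph{gates} of a face $F$ of $\Gamma(E)$ are the edges of $E$ incident with a triangle in $F$.
If $E'$ is the set of these gates, then $F$ is also a face of $\Gamma(E')$.
Indeed, the face $F'$ of $\Gamma(E')$ containing $F$ has the same triangles as $F$, so it contains no edge of $E$ and no end of such an edge.
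Moreover, a path $P_v$ starting outside $F'$ cannot enter $F'$, because it never leaves $\Gamma(E')$ after meeting it.

To \emph{cut} a face $F$ at a triangle $\tau\subseteq F$ means to add to $E$ all edges of $\tau$ outside $T\cup\Gamma_0$.
This splits $F$ into $\tau$ and at most three other faces, each of which has one new gate.
The newly added parts of the paths $P_v$ consist of a bounded number of closed subarcs of curves, called \emph{walls}.
Each wall lies in $F$, except possibly for one end.

Starting with $E=\emptyset$, we construct graphs $\Gamma_0\subseteq\Gamma_1\subseteq\cdots$ of the form $\Gamma(E)$.
In \emph{step} $r$, every face $F$ of $\Gamma_{r-1}$ is cut at a triangle $\tau_F$, to be chosen in Section~\ref{sec:cuts}.
Then every resulting face that has three gates and is not a triangle is cut again, at the median in $T^*$ of the three triangles at its gates.
By induction, every face of $\Gamma_r$ is a triangle or has at most two gates.

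Call a non-negative function $\Phi$ on open sets \emph{superadditive} if $\Phi(D_1)+\Phi(D_2)\leq\Phi(D)$ whenever $D_1$ and $D_2$ are disjoint open subsets of $D$.
The construction has the following properties:
\begin{props}[resume*=main]
\item\label{p:walls} in each face of $\Gamma_{r-1}$, step $r$ creates a bounded number of faces and walls, and a curve lying in that face meets $\Gamma_r$ only if it meets one of these walls,
\item\label{p:old} there is a bounded number $c$ such that, for every face $F$ of every $\Gamma_r$, the family $\calO(F)$ of curves of $\calF$ meeting $\partial F$ has a proper coloring with colors $1,\ldots,c$,
\item\label{p:half} given a superadditive $\Phi$, the triangle $\tau_F$ can be chosen so that every face $F'\subseteq F$ of $\Gamma_r$ is a triangle or satisfies $\Phi(F')\leq\Phi(F)/2$.
\end{props}
Property \ref{p:walls} holds because every new vertex lies on a wall.
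For \ref{p:old}, a curve of $\calO(F)$ passes through a vertex of $\partial F$ outside $\Gamma_0$.
This vertex lies on one of the at most six paths $P_v$ from the ends of the gates of $F$, so \ref{p:nbr} applies.
Fix such a coloring of each $\calO(F)$.
For \ref{p:half}, every edge of the subtree of $T^*$ corresponding to $F$ splits $F$ into two faces, at most one of which has $\Phi$ greater than $\Phi(F)/2$.
Direct the edge towards that face, if it exists, and let $\tau_F$ be a node with no outgoing edge.

\section{Coloring}

Let $L$ be the least power of $2$ with $(3/2)^L>4n$, so that $L=O(\log n)$.
A \emph{scale} is a power of $2$ between $\log_2L$ and $L$.
For a scale $\ell$, an \emph{$\ell$-epoch} is an interval of steps $(s,s+\ell]\subseteq(0,L]$, where $s$ is a multiple of $\ell$.
A curve of $\calF$ \emph{belongs} to this epoch if it meets $\Gamma_{s+\ell}$ but not $\Gamma_s$.

Consider an $\ell$-epoch $J=(s,t]$, a face $F$ of $\Gamma_s$, a wall $w$ created in $F$ during $J$, and a color $\gamma\in\{1,\ldots,c\}$.
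Let $w_\gamma$ be the smallest subarc of $w$ containing all points of $w$ that lie on curves of color $\gamma$ in $\calO(F)$; it may be a point or empty.
Each end of $w_\gamma$ lies on such a curve.
Follow that curve from this end until it first reaches $\Gamma_s$, and call the traversed arc a \emph{$\gamma$-guard}.
Let $\Gamma_{J,\gamma}$ be the union of $\Gamma_s$ and the $\gamma$-guards of all walls created during $J$.
It is a connected subgraph of $H$.

A curve belonging to $J$ is \emph{$\ell$-special} if it is in $\calC(\Gamma_s)$ or in $\calC(\Gamma_{J,\gamma})$ for some $\gamma$.
Otherwise it is \emph{$\ell$-plain}, and then it is free for $\Gamma_s$.
By \ref{p:chords}, the $\ell$-special curves of one $\ell$-epoch have chromatic number $O(M)$.
We will choose the triangles $\tau_F$ so that
\begin{props}[resume*=main]
\item\label{p:end} every curve of $\calF$ meets $\Gamma_L$,
\item\label{p:plain} for every scale $\ell$, the $\ell$-plain curves split into a bounded number of classes so that any two crossing curves of one class belong to the same $\ell$-epoch.
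\end{props}

These two properties imply \eqref{eq:main}.
To see this, let $\calF_\ell$ consist of the curves for which $\ell$ is the least scale at which they are plain.
By \ref{p:end}, the curves in no $\calF_\ell$ are $L$-special, so they can be colored with $O(M)$ colors.
By \ref{p:plain}, the chromatic number of $\calF_\ell$ exceeds that of its worst single $\ell$-epoch by at most a bounded factor.

Suppose $\ell$ is the least scale, so that $\ell=O(\log L)$.
By \ref{p:walls} and \ref{p:nbr}, the curves first met in any one step have bounded chromatic number.
Hence $\chi(\calF_\ell)=O(\log L)$.
Now suppose $\ell$ is any other scale.
Every curve of $\calF_\ell$ is $(\ell/2)$-special, and an $\ell$-epoch consists of two $(\ell/2)$-epochs.
Hence $\chi(\calF_\ell)=O(M)$.
There are $O(\log L)$ scales, so $\chi(\calF)=O(M\log L)=O(M\log\log n)$.

\section{Choice of the cuts}\label{sec:cuts}

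Let $J=(s,t]$ be an $\ell$-epoch and $F$ a face of $\Gamma_s$.
The \emph{$\gamma$-anchors} of $(J,F)$ are the $\gamma$-guards of the walls $w$ created in $F$ during $J$, together with the components of $w\setminus w_\gamma$ for these walls.
By \ref{p:walls}, there are $2^{O(\ell)}$ of them.
For every color $\gamma$,
\begin{props}[resume*=main]
\item\label{p:meet} every $\ell$-plain curve that belongs to $J$ and lies in $F$ meets a $\gamma$-anchor of $(J,F)$,
\item\label{p:avoid} a $\gamma$-anchor of $(J,F)$ avoids every curve of color $\gamma$ in $\calO(F)$ that does not contain it, and every curve that is free for $\Gamma_t$.
\end{props}
For \ref{p:meet}, suppose the curve $X$ meets no $\gamma$-anchor.
Then it avoids $\Gamma_{J,\gamma}$, and by \ref{p:walls} it meets $w_\gamma$ for some wall $w$.
Both ends of $w_\gamma$ are in $\Gamma_{J,\gamma}$, so $X\in\calC(\Gamma_{J,\gamma})$ and $X$ is special.
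The first part of \ref{p:avoid} follows from the definition of $w_\gamma$ and the fact that curves of one color are disjoint.
The second part follows from \ref{p:free}, because walls and guards have both ends in $\Gamma_t$.

Let $k=c(c+1)+1$, and let $t$ be the last step of an $\ell$-epoch.
An open subset $D$ of a face $F$ of $\Gamma_t$ is \emph{$(\ell,t)$-bad} if there is a connected family $\calK$ of curves that lie in $D$ and are free for $\Gamma_t$ such that
\begin{enumerate}[label=\textup{(\alph*)}, noitemsep, topsep=1.5mm, leftmargin=*]
\item\label{b:tip} every curve of $\calO(F)$ that meets $\bigcup\calK$ has an endpoint in $D$,
\item\label{b:many} $\bigcup\calK$ is met by $\ell$-plain curves from $k$ different $\ell$-epochs contained in $(0,t]$.
\end{enumerate}
For an open set $D$, let $\nu_{\ell,t}(D)$ be the maximum number of pairwise disjoint $(\ell,t)$-bad subsets of $D$.
This function is superadditive and is determined by the first $t$ steps.
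The key fact is that there is a bounded number $C$ such that, however the triangles $\tau_F$ have been chosen,
\begin{props}[resume*=main]
\item\label{p:pack} $\nu_{\ell,t}(F)\leq 2^{C\ell}$ for every face $F$ of $\Gamma_t$.
\end{props}

\begin{proof}[Proof of \ref{p:pack}]
Consider a bad set $D\subseteq F$ with its family $\calK$.
For an $\ell$-epoch $J=(s,s+\ell]$ contained in $(0,t]$, let $F_J$ be the face of $\Gamma_s$ containing $F$.
Take $k$ curves from different epochs as in \ref{b:many}.
They are all in $\calO(F)$, and some $c+2$ of them have the same color $\gamma_0$ there.
Let $X_3$ be the one among these with the latest epoch $J_3$.
The other $c+1$ are in $\calO(F_{J_3})$, and two of them have the same color $\gamma_3$ there.
Call these two $X_1$ and $X_2$, so that their epochs satisfy $J_1<J_2$.
Let $\gamma_2$ be the color of $X_1$ in $\calO(F_{J_2})$, and let $\gamma_1=1$.

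For $j=1,2,3$, the curve $X_j$ lies in $F_{J_j}$, so by \ref{p:meet} it meets a $\gamma_j$-anchor $q_j$ of $(J_j,F_{J_j})$.
The \emph{type} of $D$ consists of $\gamma_0$ and the three triples $(J_j,\gamma_j,q_j)$.
There are at most $L\leq 2^\ell$ epochs, so there are $2^{O(\ell)}$ types.
It remains to bound the number of pairwise disjoint bad sets of one type by a constant.

Suppose there are $13\cdot 58$ such sets.
The three curves $X_j$ of one set have endpoints in at most six of the sets.
A directed graph with out-degrees at most $6$ is $13$-colorable, so we can keep $58$ sets such that no curve $X_j$ of one set has an endpoint in another.
By \ref{b:tip}, the curves $X_j$ of one set then avoid the families $\calK$ of the other sets.
In particular, all the curves $X_j$ are distinct, and having color $\gamma_0$ they are pairwise disjoint.
Discard the at most three sets for which some $X_j$ contains $q_1$, $q_2$ or $q_3$.

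For the remaining sets $D$, of which there are at least $55$, the unions
\begin{equation*}
Z(D)=X_1\cup X_2\cup X_3\cup\bigcup\calK
\end{equation*}
are pairwise disjoint.
The anchor $q_j$ meets $Z(D)$ in exactly one point $z_j(D)$, which lies on $X_j$.
Indeed, $X_j$ crosses the curve containing $q_j$ only once.
The curves $X_h$ with $h<j$ have color $\gamma_j$ in $\calO(F_{J_j})$, while the curves $X_h$ with $h>j$ and those of $\calK$ are free for the graph at the end of $J_j$.
So all of these avoid $q_j$, by \ref{p:avoid}.
Since $\bigcup\calK$ is connected and meets each $X_j$, the set $Z(D)$ contains a tree with leaves $z_1(D)$, $z_2(D)$, $z_3(D)$ that is otherwise disjoint from $q_1\cup q_2\cup q_3$.

Any two anchors intersect in a connected set, possibly empty.
Hence the part of $q_j$ outside the other two anchors has at most three components, and one of them contains $z_j(D)$.
As $55>2\cdot 3^3$, some three sets $D$ use the same three components.
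These components are pairwise disjoint, and together with the three trees they form a $K_{3,3}$-minor in the plane, which is impossible.
\end{proof}

We can now specify the cuts.
After step $r$, define the superadditive function
\begin{equation*}
\Phi_r(D)=\Bigl(\frac32\Bigr)^r\frac{|\{X\in\calF\colon X\subset D\}|}{n}+\sum_{\ell}\sum_{t}\Bigl(\frac32\Bigr)^{r-t}\frac{\nu_{\ell,t}(D)}{2^{(C+1)\ell}},
\end{equation*}
where $\ell$ ranges over the scales and $t$ over the positive multiples of $\ell$ with $t\leq r$.
In step $r+1$, choose the triangles $\tau_F$ by applying \ref{p:half} to $\Phi_r$.

We claim that $\Phi_r(F)\leq 4$ for every face $F$ of $\Gamma_r$.
This is clear for $r=0$.
Suppose it holds for $r$, and let $F'$ be a face of $\Gamma_{r+1}$.
A triangle contains no curve, so $\Phi_r$ vanishes on it.
Hence $\Phi_r(F')\leq 2$ in all cases.
By \ref{p:pack}, the new terms with $t=r+1$ contribute at most $\sum_\ell 2^{-\ell}\leq 1$.
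Thus $\Phi_{r+1}(F')\leq\frac32\cdot 2+1=4$.

Since $(3/2)^L>4n$, the claim yields \ref{p:end}.
Choose a bounded integer $A$ with $(3/2)^A>4\cdot 2^{C+1}$.
The claim also yields
\begin{props}[resume*=main]
\item\label{p:clean} no face of $\Gamma_{t+A\ell}$ is $(\ell,t)$-bad, whenever $t+A\ell\leq L$.
\end{props}

\begin{proof}[Proof of \ref{p:plain}]
Fix a scale $\ell$.
For each $\ell$-epoch $(s,s+\ell]$, call the components of the family of curves free for $\Gamma_s$ the \emph{clusters} of this epoch.
By \ref{p:free}, a cluster is contained in exactly one cluster of each earlier epoch, its \emph{ancestor}.

Let $\calK$ be a cluster of $(s,s+\ell]$, lying in a face $D$ of $\Gamma_s$.
If a curve meets both $\Gamma_s$ and $\bigcup\calK$, then its piece meeting $\bigcup\calK$ is not a chord, so the curve has an endpoint in $D$.
Therefore, if $t=s-A\ell$ is positive, then $D$ and $\calK$ satisfy \ref{b:tip}, and by \ref{p:clean} they violate \ref{b:many}.
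It follows that $\bigcup\calK$ is met by $\ell$-plain curves from fewer than $k+A$ earlier epochs.

Going through the epochs in order, give each cluster one of $k+A$ labels, different from the labels of its ancestors in those earlier epochs.
Give each $\ell$-plain curve the label of the cluster of its own epoch that contains it.
Suppose two $\ell$-plain curves $X$ and $Y$ cross and $X$ belongs to an earlier epoch than $Y$.
Both are free at the start of the epoch of $X$, so they lie in the same cluster of that epoch.
This cluster is an ancestor of the cluster of $Y$, and so $X$ and $Y$ receive different labels.
\end{proof}

\section{Chords}\label{sec:chords}

It remains to prove \ref{p:chords}.
Curves in different faces of $\Gamma$ are disjoint, so we fix a face $F$ and work in the disk $\Delta=\Delta_F$.
By \ref{p:pieces}, at the cost of a bounded factor, we can keep only a set of pairwise disjoint chords and a family $\calC\subseteq\calC(\Gamma)$ of curves each crossing at least one of them.

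The chords divide $\Delta$ into \emph{cells}, which form a tree.
Root it at any cell, regarded as the highest one.
For a chord $e$, let $R_e$ be the cell directly above $e$, and let $e^+$ be the chord directly above $R_e$, if there is one.
A curve crosses each chord at most once, so the cells it visits form a path.
The highest of them is its \emph{top cell}, and its part in that cell is its \emph{top part}.
The one or two chords of the top cell that it crosses are its \emph{top chords}.
A curve \emph{passes at} $e$ if it crosses both $e$ and $e^+$.
Thus a curve crossing $e$ either passes at $e$ or has $e$ as a top chord.

Call two curves \emph{linked} if they cross each other and cross a common chord.
We show that
\begin{props}[resume*=main]
\item\label{p:unlinked} every subfamily of $\calC$ without linked pairs has bounded chromatic number.
\end{props}
Two linked curves form a triangle with the curve containing their common chord.
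So for $\omega=2$, property \ref{p:unlinked} gives \ref{p:chords} and completes the proof of the theorem.

Fix a subfamily without linked pairs, and disregard all other curves.
Call a curve \emph{inner} if it crosses each of its top chords $e$ between two curves that pass at $e$, and \emph{outer} otherwise.

From each end of each chord $e$, draw a spur along $e$ that stops just before the first curve passing at $e$.
If no curve passes at $e$, draw instead one spur that stops just before the other end.
A curve meets spurs only on its top chords, so every outer curve crosses them once or twice.
A closed curve following $\partial\Delta$ and going around all the spurs then crosses every outer curve two or four times.
By the Rok--Walczak theorem, the outer curves have bounded chromatic number.

Let $Y$ be an inner curve with a top chord $e$.
The two passing curves around it are disjoint from each other and from $Y$.
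Together with parts of $e$ and $e^+$, they bound a \emph{strip} in $R_e$, inside which $Y$ must end.
Hence $Y$ has only one top chord.
It consists of its top part, a middle part, and a \emph{bottom part} in the lowest cell it visits.

We claim that every crossing of two inner curves is between a top part and a bottom part.
Let $X$ and $Y$ cross in a cell $R$.
At most one of them enters $R$ from above, so we can assume that $R=R_e$, where $e$ is the top chord of $Y$.
Then $X$ meets the strip of $Y$ and does not cross $e$.
Suppose $X$ crosses $e^+$.
Then it avoids the two curves bounding the strip, so it ends in the strip, and the crossing is on its bottom part.
Otherwise, $R$ is the top cell of $X$, with a top chord $e'\neq e$.
The four curves bounding the strips of $X$ and $Y$ all cross $e^+$, so they are pairwise disjoint.
As the strips lead to different chords, they are disjoint too, which is a contradiction.

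In each open cell, contract every component of the union of the top and bottom parts of inner curves to a point.
The middle parts become the edges of a plane multigraph, which has no loops because the two ends of an edge lie in different cells.
Color its vertices properly with four colors, and give each inner curve the color of the component containing its top part.
If the bottom part of $X$ crosses the top part of $Y$, then $X$ and $Y$ receive the colors of the two ends of the edge given by $X$.
So the coloring is proper, which proves \ref{p:unlinked}.

\section{Larger cliques}\label{sec:cliques}

To prove \ref{p:chords} for all $\omega$, we split $\calC$ into $O(M)$ subfamilies without linked pairs.
The top parts in one cell have bounded chromatic number, by the Rok--Walczak theorem applied to a closed curve following the boundary of the cell.
So we can assume that all top parts are pairwise disjoint.
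Two crossing curves are then linked if and only if one of the following holds:
\begin{enumerate}[label=\textup{(\Alph*)}, noitemsep, topsep=1.5mm, leftmargin=*]
\item\label{l:below} they cross in a cell that is the top cell of neither,
\item\label{l:top} they cross in the top cell of one of them, and the other passes at one of its top chords.
\end{enumerate}
Indeed, in case \ref{l:below} both cross the chord above the cell.
If they cross in the top cell of $Y$, then the other curve enters this cell from above, and it can reach a chord crossed by $Y$ only through a top chord of $Y$.

First, consider only the curves with two top chords.
The \emph{floor} of a cell is its boundary without the chord above it, or without one point of $\partial\Delta$ in the case of the root.
Orient each floor from left to right.
Every top part joins two points of a floor, and the intervals between such pairs of points are nested or disjoint.
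Redraw the top parts so that they run very close to their intervals and remain disjoint.
A new top part crosses exactly the curves that enter the cell from above and leave it within the interval.
These are the curves with such a route that crossed the old top part.
Thus no new crossing pair arises, and all linked pairs still cross.

Now take a chord $e$ and the arc of $\partial\Delta$ that follows it on the floor of $R_e$.
Among the top parts running along this arc, those starting on $e$ are the closest to it.
So they can be pushed across $\partial\Delta$ there without creating crossings.
After this is done for all $e$, every curve crosses $\partial\Delta$ exactly twice.
The Rok--Walczak theorem gives a coloring with a bounded number of colors that separates all linked pairs of these curves.

Next, consider only the curves with one top chord.
Any pairwise linked curves of this kind cross a common chord, namely the deepest of their top chords.
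Hence at most $\omega-1$ of them are pairwise linked.
Removing the top parts leaves pseudo-segments whose crossings are exactly those of type \ref{l:below}.
So $\chi_{\omega-1}(n)$ colors separate all pairs of that type.

Fix one color class.
From each of its curves $Y$, with top chord $e$, remove the part in the lowest cell.
Moreover, following $Y$ upwards from $e$, stop it just after its last crossing in $R_e$ with a curve passing at $e$, or just after $e$ if there is none.
All crossings of type \ref{l:top} survive, and we claim that no others do.
Any other surviving crossing would be between the top part of some $Y$ and a curve $X$ passing through $R_e$ at a chord different from $e$.
The curve $X$ divides $R_e$ in two, with $e$ and all curves passing at $e$ on the same side.
Once $Y$ has crossed $X$, it cannot return to that side, so this crossing has been removed.

The shortened curves are therefore pseudo-segments with clique number at most $\omega-1$.
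Another $\chi_{\omega-1}(n)$ colors separate all pairs of type \ref{l:top}.
In total we have used $O(M)$ subfamilies.
Together with \ref{p:unlinked}, this proves \ref{p:chords} and the theorem.

\section{Other geometric shapes}

L-shapes in general position are pseudo-segments, so the theorem contains the bound of \cite{Wal20} and extends it to larger clique numbers.
Nothing similar holds for axis-parallel boxes in $\setR^3$: Tomon \cite{Tom26} constructed triangle-free families of $n$ boxes with independence number $O(n\log\log n/\log n)$.

Two questions are not settled here.
The first is whether the bound $O(\log\log n)$ holds for triangle-free families of arbitrary curves.
The proof above does not give this, because \ref{p:chords} fails when a curve may cross a chord twice, as can be seen by drawing a chord around each probe in the construction of \cite{PKK+14}.
The second is the right exponent of $\log\log n$ for $\omega\geq 3$.
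For arbitrary curves it is at least $\omega-1$ \cite{KW17}, while for segments it may be $1$ for every $\omega$.

\end{document}
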